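\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{rmk}{Remark}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Bernoulli steady Euler flows in a solid torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37D25, 37A25, 35Q31, 76B03}

\begin{abstract}
We construct smooth steady solutions of the incompressible Euler equations in bounded domains of Euclidean three-space whose flow is Bernoulli with respect to volume and has non-zero Lyapunov exponents. In particular, almost every streamline is dense in the domain. The domain is a solid torus with real analytic boundary, which can be taken close to a round torus of large aspect ratio, or of any knot type. The solution can be irrotational or a Beltrami field. We also find an open set of domains bounded by four tori, each of which carries ergodic steady solutions of positive entropy. The return maps of these flows are perturbations of a map of Katok type.
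\end{abstract}

\maketitle

\section{Introduction}

In 1965 Arnold \cite{Arn65} described the analytic steady flows of an ideal fluid in a bounded domain of $\R^3$. Unless velocity and vorticity are everywhere collinear, the domain splits into finitely many cells fibered by invariant tori or annuli. For the exceptional flows, and above all for the \emph{Beltrami fields} $\curl u=\lambda u$, he expected streamlines as complicated as the orbits of celestial mechanics. The computations of H\'enon \cite{Hen66} suggested that a single streamline can fill a three-dimensional region (see \cite[Chapter II]{AK98}). The same fields describe force-free and, for $\lambda=0$, vacuum magnetic fields, and field lines that fill a volume are a common assumption in plasma physics (see \cite{Gra67}). This leads to the following problem: \emph{can a steady Euler flow in a Euclidean domain be ergodic, or at least have positive entropy with respect to volume?}

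The purpose of this paper is to answer both questions affirmatively. We show (see Theorem \ref{main}) that there are solid tori in $\R^3$ carrying a steady Euler flow which is Bernoulli and has non-zero Lyapunov exponents almost everywhere. If the domain is allowed four boundary components, then ergodicity and positive entropy persist under all small deformations of the domain (see Theorem \ref{stable}).

The strongest earlier results give chaos on sets that are not known to have positive volume. Enciso, Peralta-Salas and Romaniega \cite{EPR23} proved that a random Beltrami field in $\R^3$ has horseshoes. Berger, Florio and Peralta-Salas \cite{BFP23} constructed Beltrami fields whose renormalized return maps approximate every area preserving map of the disc. Neither ergodicity nor positive metric entropy follows from such an approximation. If the Riemannian metric may be adapted to the flow, every Reeb field becomes a steady Euler flow \cite{EG00}, and Anosov examples exist. If the Euler equations are dropped, there are even exponentially mixing incompressible flows on $\T^3$ \cite{JZ26}. For the Euclidean metric we know of no earlier steady Euler flow proved to have positive metric entropy, or a streamline dense in an open set.

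Our starting point is the Katok map \cite{Kat79} in the form studied by Pesin, Senti and Zhang \cite{PSZ}. They slow down a toral automorphism near a fixed point by an exact power $|s|^{2\alpha}$. This makes the loss of hyperbolicity quantitative, and they combine the resulting cone estimates with the topological conjugacy to the automorphism. They use these two ingredients to build a Young tower, while we use them to control perturbations. For $\alpha=1/3$ the slowed-down map becomes, on the quotient by $\pm\mathrm{Id}$, the time-one map of a cubic Hamiltonian, and the cones are contracted at a rate proportional to the distance from the neutral point. This is exactly what is needed to absorb a $C^2$ small perturbation which keeps the $1$-jet at that point. We slow down three fixed points and blow up a fourth one to a boundary circle. The result is a map of the disc whose Bernoulli property is stable up to fifteen scalar conditions, as long as the boundary stays invariant.

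Invariance of the boundary is a condition of infinite codimension, but for a fluid it is simply the boundary condition. We therefore take the domain as the unknown. In a long tube with slowly varying cross-section, the irrotational steady flow is close to a planar potential flow driven by a moving wall. Such planar flows approximate every area preserving isotopy, and a degree argument then meets the fifteen conditions exactly.

Several of these ingredients have predecessors. Stability of smooth pseudo-Anosov models under perturbations that preserve a finite jet is due to Gerber \cite{Ger85}. Berger and Turaev \cite{BT19} observed that a blown-up automorphism stays hyperbolic under perturbations which preserve the boundary circles. Increasing quadratic forms were used in this setting by Lewowicz \cite{Lew80}. Beltrami fields in thin tubes were analyzed by Enciso and Peralta-Salas \cite{EP15}, who used them to produce invariant tori. Glass and Horsin \cite{GH10} used potential flows to steer curves in a planar fluid, and stirring along pseudo-Anosov braids goes back to Boyland, Aref and Stremler \cite{BAS00}.

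The paper is organized as follows. Section \ref{sec:model} defines the model map and Section \ref{sec:results} states the results. Section \ref{sec:tubes} describes steady flows in slender tubes. In Section \ref{sec:near} we establish the ergodic properties of maps near the model, and in Section \ref{sec:stir} we approximate the model by potential flows. The theorems are proved in Section \ref{sec:proof}.

\section{Definition of the model map}\label{sec:model}

Let $A=\left(\begin{smallmatrix}13&8\\8&5\end{smallmatrix}\right)$ act on $\T^2=\R^2/\Z^2$ and let $\Lambda>1$ be its larger eigenvalue. The map $A$ fixes all points of $\frac14\Z^2$, in particular the four \emph{half-periods}, that is, the points of $\frac12\Z^2$. Near a half-period we use orthonormal coordinates $s=(s_1,s_2)$ along the unstable and stable directions, and write $s_1+is_2=|s|e^{i\theta}$.

Fix a small $r_0>0$ and a non-decreasing function $\psi$, smooth on $(0,\infty)$, such that $\psi(w)=(w/r_0)^{1/3}$ for $0\le w\le r_0/2$ and $\psi(w)=1$ for $w\ge r_0$. The time-one map of the system
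\begin{equation}\label{slow}
\dot s_1=s_1\,\psi(|s|^2)\log\Lambda,\qquad \dot s_2=-s_2\,\psi(|s|^2)\log\Lambda
\end{equation}
equals $A$ for $|s|^2\ge\Lambda^2r_0$. To \emph{slow down} a half-period is to replace $A$ near it by this map. We treat two cases in parallel.
\begin{itemize}
\item[(I)] The three non-zero half-periods are slowed down.
\item[(II)] No half-period is slowed down.
\end{itemize}
Let $f_0$ be the resulting homeomorphism of $\T^2$. We regard $\psi$ as a function on $\T^2$, equal to $\psi(|s|^2)$ near the slowed points and to $1$ elsewhere. The system \eqref{slow} is Hamiltonian for the form $\omega=\psi^{-1}ds_1\wedge ds_2$, with Hamiltonian $s_1s_2\log\Lambda$. Hence $f_0$ preserves $\omega$. It also commutes with $-\mathrm{Id}$.

Let $\Omega^\circ$ be the quotient by $\pm\mathrm{Id}$ of the torus with the half-periods removed. We complete it to a compact surface $\Omega$ as follows.

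At a slowed half-period we add one point and use the chart
$$
z=X+iY=|s|^{2/3}e^{2i\theta}.
$$
Near $z=0$ we have
$$
\omega=\tfrac34r_0^{1/3}\,dX\wedge dY,\qquad s_1s_2=\tfrac12Y(X^2+Y^2),\qquad \psi=r_0^{-1/3}|z|.
$$
Thus the induced map is the time-one map of a cubic Hamiltonian. It is smooth, and its derivative at $z=0$ is the identity. We call the added points \emph{neutral} and denote their set by $\mathcal P$.

At each remaining half-period we add a boundary circle and use the coordinates $\theta\in\R/\pi\Z$ and $\rho=|s|^2/2\ge0$. In these coordinates $\omega=d\rho\wedge d\theta$, and $A$ is smooth up to $\rho=0$.

We obtain a $C^\infty$ diffeomorphism $F_0$ of $\Omega$ preserving the smooth area form $\omega$. We call it the \emph{model map}. By Moser's theorem we may identify $\Omega$ with the closed unit disc $D$ in Case I, and with $D$ minus three open discs in Case II, so that $\omega$ is a constant multiple of the Euclidean area. The points $(\frac14,0)$ and $(0,\frac14)$ give two hyperbolic fixed points $q_1,q_2\in\Omega^\circ$. For $F$ close to $F_0$ we denote their continuations by $q_1(F)$, $q_2(F)$, and we set
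\begin{equation}\label{jet}
j(F)=\Bigl(F(p)-p,\ DF(p)-\tfrac12(\tr DF(p))\,\mathrm{Id}\Bigr)_{p\in\mathcal P}\in\R^{N}.
\end{equation}
Here $N=15$ in Case I and $N=0$ in Case II.

We will use two more standard consequences of Moser's theorem. First, a diffeomorphism of $\Omega$ which preserves a smooth area form and each boundary component extends to an area preserving diffeomorphism over discs glued to the boundary. Second, the group of diffeomorphisms of $D$ preserving the area form is connected by smooth paths, since by Smale's theorem this holds for the group of orientation preserving diffeomorphisms.

\section{Main Results}\label{sec:results}

Let $M\subset\R^3$ be a compact connected domain with smooth boundary and outer normal $\mathbf n$. A \emph{steady Euler flow} in $M$ is a vector field $u$ with
$$
(u\cdot\nabla)u+\nabla p=0,\qquad \dv u=0,\qquad u\cdot\mathbf n|_{\partial M}=0
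$$
for some function $p$. For a constant $\lambda$, every solution of
\begin{equation}\label{beltrami}
\curl u=\lambda u,\qquad \dv u=0,\qquad u\cdot\mathbf n|_{\partial M}=0
\end{equation}
is a steady Euler flow, with $p=-|u|^2/2$. All our solutions are $C^\infty$ up to the boundary. Ergodic properties of $u$ refer to its flow and to the normalized volume on $M$. We call $u$ \emph{hyperbolic} if it has no zeros and almost every point has one positive and one negative Lyapunov exponent. By Pesin's formula a hyperbolic field has positive metric entropy. A flow is \emph{Bernoulli} if each of its time-$t$ maps, $t\ne0$, is isomorphic to a Bernoulli shift.

A \emph{core curve} is an embedded closed real analytic curve $\gamma$ of length $2\pi$ whose normal bundle has trivial holonomy. The main example is the unit circle. For large $R$ let $\mathcal T_R$ be the set of points at distance at most $1$ from the dilated curve $R\gamma$. A solid torus is \emph{$(r,\delta)$-close} to $\mathcal T_R$ if its boundary is the normal graph over $\partial\mathcal T_R$ of a function of $C^r$ norm less than $\delta$.

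\begin{thm}\label{main}
Let $\gamma$ be a core curve, $r\ge2$ and $\delta>0$. For every sufficiently large $R$ there is $\lambda_0>0$ such that for every $\lambda\in(-\lambda_0,\lambda_0)$ there exist
\begin{enumerate}
\item a solid torus $M$ with real analytic boundary which is $(r,\delta)$-close to $\mathcal T_R$;
\item a solution $u$ of \eqref{beltrami} in $M$ which is hyperbolic and Bernoulli.
\end{enumerate}
\end{thm}

Dilating the domain multiplies $\lambda$ by an arbitrary positive number. Moreover, every knot type contains a core curve. Indeed, the holonomy angle is $2\pi$ times the writhe, up to sign, and along a suitable isotopy of analytic curves the writhe passes through an integer. This gives the following result.

\begin{cor}
For every $\lambda\in\R$ and every knot type there are a solid torus of that type with real analytic boundary and a solution of \eqref{beltrami} in it which is mixing and has positive metric entropy. Almost all of its streamlines are dense in the solid torus.
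\end{cor}

The next result shows that ergodic steady flows occur for an open set of domains.

\begin{thm}\label{stable}
There is a domain $M\subset\R^3$, bounded by four real analytic tori, with the following properties:
\begin{enumerate}
\item it carries a hyperbolic Bernoulli solution of \eqref{beltrami} with $\lambda=0$;
\item every domain $M'$ sufficiently close to $M$ in the $C^\infty$ topology carries, for every sufficiently small $|\lambda|$, a hyperbolic ergodic solution of \eqref{beltrami}.
\end{enumerate}
\end{thm}

\begin{rmk}
In a solid torus the solution of \eqref{beltrami} with $\lambda=0$ is unique up to a constant factor. For $\lambda=0$, Theorem \ref{main} thus says that the vacuum magnetic field confined by a suitable toroidal wall is Bernoulli.
\end{rmk}

\begin{rmk}
The freedom to choose the boundary is essential to the proof. We make no claim about a prescribed domain, or about Beltrami fields on $\R^3$ or $\T^3$ such as the ABC flows.
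\end{rmk}

\section{Steady flows in slender tubes}\label{sec:tubes}

\subsection{Definition of tubes}
A \emph{tube} is a compact domain $U\subset(\R/2\pi\Z)\times\R^2$ whose boundary is smooth and transverse to every plane $\{t\}\times\R^2$, and whose sections $\Omega_t=\{x:(t,x)\in U\}$ are connected and all have the same area. Let $n$ be the outer unit normal of $\Omega_t$ in the plane and $V$ the normal velocity of $\partial\Omega_t$. Since $\int_{\partial\Omega_t}V=0$, the problem
\begin{equation}\label{neumann}
\Delta_x\varphi_0=0\ \text{ in }\Omega_t,\qquad \partial_n\varphi_0=V\ \text{ on }\partial\Omega_t
\end{equation}
has a unique solution with zero mean on each section. The field $\partial_t+\nabla_x\varphi_0$ is tangent to $\partial U$. Its flow defines area preserving diffeomorphisms $L_t:\Omega_0\to\Omega_t$, $0\le t\le2\pi$, which we call the \emph{potential flow} of the tube. By the Schauder estimates it depends continuously on the tube in the $C^\infty$ topology.

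Parametrize the core curve $\gamma$ by arclength, and let $n_1,n_2$ be a parallel orthonormal normal frame. It is periodic and analytic, and $n_i'=\kappa_i\gamma'$. The analytic function $\kappa=(\kappa_1,\kappa_2)$ is not identically zero. For large $R$ the map
$$
(t,x)\mapsto R\gamma(t)+x_1n_1(t)+x_2n_2(t)
$$
takes $U$ diffeomorphically onto a domain $U_R\subset\R^3$. Put $\eps=1/R$ and $\varrho=1+\eps\,\kappa(t)\cdot x$. In these coordinates the Euclidean metric is $R^2\varrho^2dt^2+|dx|^2$.

Let $\Theta$ be the multivalued harmonic function on $U_R$ with zero normal derivative such that $\Theta-t$ is single-valued. It is unique up to a constant. The field
\begin{equation}\label{hR}
h_R=R^2\nabla\Theta=\varrho^{-2}(\partial_t\Theta)\,\partial_t+\eps^{-2}\nabla_x\Theta
\end{equation}
solves \eqref{beltrami} with $\lambda=0$.

\subsection{The slender limit}
From now on a \emph{family} means a smooth family whose parameter $c$ ranges over a closed Euclidean ball $\mathcal B$.

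\begin{prop}\label{slender}
For large $R$ the field $h_R$ is transverse to the sections. Its return map to $\Omega_0$ converges to $L_{2\pi}$ in $C^\infty$ as $R\to\infty$, and its return time is
\begin{equation}\label{time}
\tau(x)=2\pi+2\eps\int_0^{2\pi}\kappa(t)\cdot L_t(x)\,dt+O(\eps^2).
\end{equation}
These statements hold uniformly over any family of tubes.
\end{prop}

\begin{proof}
Write $\varrho h_R=m^t\partial_t+m^x$. The equation and the boundary condition for $\Theta$ read
\begin{equation}\label{cons}
\partial_tm^t+\dv_xm^x=0\ \text{ in }U,\qquad m^x\cdot n=Vm^t\ \text{ on }\partial U.
\end{equation}
We first construct a formal solution $\Theta=\sigma(t)+\eps^2\varphi(t,x)$, where
$$
\sigma=t+\sum_{k\ge1}\eps^k\sigma_k(t),\qquad \varphi=\sum_{k\ge0}\eps^k\varphi_k(t,x),
$$
the functions $\sigma_k$ and $\varphi_k$ are periodic in $t$, and $\varphi_k$ has zero mean on each section. Then
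$$
m^t=\varrho^{-1}(\sigma'+\eps^2\partial_t\varphi),\qquad m^x=\varrho\nabla_x\varphi.
$$
At order zero \eqref{cons} is \eqref{neumann}. At order $k\ge1$ the coefficients are
$$
m_k^t=\sigma_k'+a_k,\qquad m_k^x=\nabla_x\varphi_k+(\kappa\cdot x)\nabla_x\varphi_{k-1},
$$
where $a_k(t,x)$ depends only on terms of lower order. Thus \eqref{cons} is a Neumann problem for $\varphi_k$ on each section. It is solvable if and only if
$$
0=\int_{\Omega_t}\partial_tm_k^t+\int_{\partial\Omega_t}Vm_k^t=\frac{d}{dt}\int_{\Omega_t}(\sigma_k'+a_k).
$$
There is exactly one function $\sigma_k'$ with zero mean in $t$ for which this holds. This determines all terms by induction.

Let $\Theta_K$ be obtained by keeping the terms with $k\le K$. It satisfies \eqref{cons} up to errors that are $O(\eps^{K+1})$ in every $C^l$ norm. The function $w=\eps^{-2}(\Theta-\Theta_K)$ is single-valued, and we normalize it to have zero mean. For every smooth $\zeta$ it satisfies
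$$
\int_U\bigl(\varrho\nabla_xw\cdot\nabla_x\zeta+\eps^2\varrho^{-1}\partial_tw\,\partial_t\zeta\bigr)=\int_Ug_1\zeta+\int_{\partial U}g_2\zeta,
$$
with $g_1,g_2=O(\eps^{K+1})$ in every $C^l$. The domain $U$ is fixed, the coefficients are bounded in every $C^l$, and the ellipticity constant is at least $\eps^2/2$. Taking $\zeta=w$ gives $\|w\|_{H^1}=O(\eps^{K-1})$. In the usual proof of regularity up to the boundary, each further derivative costs a fixed power of the ellipticity constant. Hence $\|w\|_{H^l}=O(\eps^{K-d_l})$ with $d_l$ independent of $K$. Taking $K$ large and using \eqref{hR}, we obtain in every $C^l$ norm
$$
dt(h_R)=1+\eps(\sigma_1'-2\kappa\cdot x)+O(\eps^2),\qquad dx(h_R)=\nabla_x\varphi_0+O(\eps).
$$
The statements on transversality and on the return map follow. Formula \eqref{time} follows by integrating $1/dt(h_R)$ over $0\le t\le 2\pi$ along a trajectory, since $\sigma_1$ is periodic. All constants are uniform over a family.
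\end{proof}

The next lemma passes from irrotational fields to Beltrami fields. Fields on different domains of a family are compared by means of a family of diffeomorphisms.

\begin{lem}\label{smalllambda}
Let $M^c$ be a family of domains, and let $h^c$ be solutions of \eqref{beltrami} with $\lambda=0$ which depend continuously on $c$ in $C^\infty$. There are $\lambda_1>0$ and solutions $u^{c,\lambda}$ of \eqref{beltrami} in $M^c$, $|\lambda|<\lambda_1$, which depend continuously on $(c,\lambda)$ in $C^2$ and satisfy $u^{c,0}=h^c$.
\end{lem}

\begin{proof}
We use the classical theory of the div-curl system \cite{YG90,BW97}. For every divergence free field $w$ tangent to $\partial M^c$ there is a unique divergence free tangent field $S^cw$ such that $\curl S^cw=w$ and the flux of $S^cw$ through every surface with boundary in $\partial M^c$ vanishes. Moreover, $\|S^cw\|_{C^{l+1,1/2}}\le C_l\|w\|_{C^{l,1/2}}$. By uniqueness and the usual compactness argument, $C_l$ can be taken independent of $c$.

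For $|\lambda|<1/(2C_2)$ the equation $u=h^c+\lambda S^cu$ has a unique divergence free tangent solution in $C^{2,1/2}$. It solves \eqref{beltrami}, and it is smooth because $S^c$ gains a derivative. These solutions are bounded in $C^{3,1/2}$. As $(c,\lambda)$ converges, each of their limit points solves the limiting equation, so uniqueness implies continuity.
\end{proof}

\section{Some properties of maps near the model map}\label{sec:near}

In this section we prove the following statement.

\begin{prop}\label{near}
There is a $C^2$ neighborhood $\mathcal N$ of $F_0$ in the group of $C^\infty$ diffeomorphisms of $\Omega$ with the following property. Suppose that $F\in\mathcal N$ preserves a smooth area form $\nu$ and that $j(F)=0$. Then:
\begin{enumerate}
\item $F$ is ergodic with respect to $\nu$ and has non-zero Lyapunov exponents;
\item if $\tau$ is a smooth positive function on $\Omega$ and $\tau(q_1(F))/\tau(q_2(F))$ is irrational, then the special flow over $F$ with roof $\tau$ is Bernoulli.
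\end{enumerate}
\end{prop}

Besides Pesin's stable manifold and absolute continuity theorems \cite{Pes77}, we use two known results.
\begin{itemize}
\item[(P1)] \cite[Theorem A]{RRTU11} Let $q$ be a hyperbolic fixed point of a $C^2$ diffeomorphism of a closed manifold preserving a smooth measure. Consider the set of points whose stable manifold meets $W^u(q)$ transversally, and the set of points whose unstable manifold meets $W^s(q)$ transversally. If both have positive measure, then they coincide mod $0$ and form one ergodic component.
\item[(P2)] \cite{Pes77}, see also \cite{LLS16}. Consider a smooth volume preserving flow without fixed points on a closed three-manifold, and an ergodic component of positive volume on which the exponents transverse to the flow are non-zero. If the flow on this component has no non-constant eigenfunctions, then it is Bernoulli.
\end{itemize}
The boundary of $\Omega$ causes no difficulty, since $F$, $\nu$ and $\tau$ extend to a sphere containing $\Omega$.

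Let $F$ preserve $\nu$, let $j(F)=0$, and suppose that $E=F_0^{-1}\circ F$ is $\eta$-close to the identity in $C^2$, with $\eta$ small. Each $p\in\mathcal P$ is fixed by $F$. The matrix $DF(p)$ is scalar, has determinant one and is close to the identity, so $DF(p)=\mathrm{Id}$. Hence $E(p)=p$ and $DE(p)=\mathrm{Id}$.

For a tangent vector $v=(v_1,v_2)$ of the torus, written in the eigendirections of $A$, let $|v|$ be its flat norm and let
$$
Q(v)=v_1^2-v_2^2.
$$
Both descend to $\Omega^\circ$.

\begin{lem}\label{cone}
If $\eta$ is small, then $F|\Omega^\circ$ lifts to a homeomorphism $f$ of $\T^2$ which fixes the half-periods and is homotopic to $A$. Away from the half-periods $Df$ and $Df^{-1}$ are bounded, and for some $c_0>0$
\begin{equation}\label{Qgrow}
Q(Df(x)v)\ge Q(v)+c_0\,\psi(x)|v|^2.
\end{equation}
\end{lem}

\begin{proof}
We begin with $f_0$. The variational equation of \eqref{slow} is
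$$
\dot v=\bigl(\psi\,(v_1,-v_2)+2\psi'\,(s\cdot v)\,(s_1,-s_2)\bigr)\log\Lambda.
$$
Its coefficients are bounded, and it gives
$$
\frac{d}{dt}Q(v)=2\bigl(\psi|v|^2+2\psi'\,(s\cdot v)^2\bigr)\log\Lambda\ge2\psi|v|^2\log\Lambda.
$$
In unit time each of $|v|$, $|s|$ and $\psi$ changes by a bounded factor. The same computation with $\psi=1$ applies to $A$. Hence $Df_0^{\pm1}$ is bounded, and $f_0$ satisfies \eqref{Qgrow} with some constant $c_1>0$.

Next we claim that $E$ has a lift $e$ close to the identity with
\begin{equation}\label{De}
\|De(x)-\mathrm{Id}\|\le C\eta\,\psi(x),\qquad \psi(e(x))\ge\tfrac12\psi(x).
\end{equation}
This is clear on compact subsets of $\Omega^\circ$.

Near a neutral point, $E(z)=z+O(\eta|z|^2)$ and $DE(z)=\mathrm{Id}+O(\eta|z|)$. So for small $a>0$ the map $z\mapsto E(az)/a$ is $O(\eta a)$-close to the identity in $C^1$ on the fixed annulus $\frac12\le|z|\le2$. Over this annulus the map $s\mapsto z$ is a smooth covering. It conjugates dilations in $s$ to dilations in $z$, and conjugation by a dilation does not change the derivative of $e$. Therefore $De=\mathrm{Id}+O(\eta a)$ where $|z|=a$. Since $\psi$ is proportional to $|z|$, this gives \eqref{De}.

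Near a boundary circle, $E$ preserves $\{\rho=0\}$. By Hadamard's lemma,
$$
E(\theta,\rho)=\bigl(\theta+\beta_1(\theta,\rho),\ \rho\,(1+\beta_2(\theta,\rho))\bigr),\qquad\|\beta_i\|_{C^1}=O(\eta).
$$
After the substitution $\rho\mapsto a\rho$ this map is $O(\eta)$-close to the identity in $C^1$ on $\frac12\le\rho\le2$, uniformly for small $a$. The same argument gives $De=\mathrm{Id}+O(\eta)$, and here $\psi=1$. This proves the claim.

The map $e$ extends continuously by fixing the half-periods. For $f=f_0\circ e$ and small $\eta$ we obtain
\begin{align*}
Q(Df\,v)&\ge Q(De\,v)+c_1\psi(e(x))|De\,v|^2\\
&\ge Q(v)+\bigl(\tfrac14c_1-C'\eta\bigr)\psi(x)|v|^2,
\end{align*}
and the lemma follows.
\end{proof}

We fix $\mathcal N$ so that Lemma \ref{cone} applies and the hyperbolic fixed points $q_i(F)$ are defined. They lift to fixed points of $f$.

\begin{lem}\label{conj}
The map $f$ is topologically conjugate to $A$.
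\end{lem}

\begin{proof}
Since $f$ is homotopic to $A$, a theorem of Franks \cite{Fra70} gives a continuous surjection $H$, homotopic to the identity, with $H\circ f=A\circ H$. We lift both maps to $\R^2$, where $H$ is at bounded distance from the identity and commutes with integer translations. It suffices to show that this lift is injective.

Suppose that $H(x)=H(y)$ with $x\ne y$. Then $|f^n(x)-f^n(y)|$ is bounded for $n\in\Z$. Assume first that $Q(y-x)\ge0$. Let $\xi_n$ be the image under $f^n$ of the segment from $x$ to $y$. It is smooth except at finitely many points. By \eqref{Qgrow}, $Df$ maps the cone $\{v_1\ge|v_2|\}$ into itself or into its opposite. The complement of the half-periods is connected, so the first alternative holds everywhere. Therefore, for $n\ge0$, the curve $\xi_n$ is the graph of a $1$-Lipschitz function of $s_1$, and its length is bounded independently of $n$.

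Put $\ell_n=\int\sqrt{Q(\xi_n')}$. This number does not exceed the length of $\xi_n$. By \eqref{Qgrow} the sequence $\ell_n$ is non-decreasing and $\ell_1>0$. Thus, for $n\ge1$, the $\xi_n$ are $1$-Lipschitz graphs with lengths between $\ell_1$ and a constant. Consequently there is $c_2>0$, independent of $n$, such that $\psi\ge c_2$ on a part of $\xi_n$ of length at least $\ell_1/2$. For vectors $v$ tangent to this part, \eqref{Qgrow} and $0\le Q(v)\le|v|^2$ give
$$
\sqrt{Q(Df\,v)}-\sqrt{Q(v)}\ge\bigl(\sqrt{1+c_0c_2}-1\bigr)|v|.
$$
Hence $\ell_n\to\infty$, which is a contradiction.

If $Q(y-x)\le0$, we apply the same argument to $f^{-1}$ and $-Q$. They satisfy an inequality of the form \eqref{Qgrow}, because $Df$ is bounded and $\psi\circ f^{-1}$ is comparable to $\psi$.
\end{proof}

\begin{lem}\label{homocl}
The Lyapunov exponents of $F$ are non-zero almost everywhere. Let $q$ be $q_1(F)$ or $q_2(F)$. For almost every $x$, the local unstable curve of $x$ meets $W^s(q)$ transversally, and the local stable curve of $x$ meets $W^u(q)$ transversally.
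\end{lem}

\begin{proof}
If $Q(v)>0$, then \eqref{Qgrow} gives
$$
Q(DF^n(x)v)\ge Q(v)\prod_{k=0}^{n-1}\bigl(1+c_0\psi(F^k(x))\bigr).
$$
Since $\psi>0$ on $\Omega^\circ$, Birkhoff's theorem shows that the product grows exponentially for almost every $x$. Almost every orbit returns infinitely often to a compact subset of $\Omega^\circ$, on which the flat norm is comparable to the norm of $\Omega$. Hence the larger exponent is positive, and the other one is negative because $F$ preserves area.

Take a typical $x$ and a short local unstable curve $W\subset\Omega^\circ$ through it, and lift $W$ to the torus. The diameters of its backward images tend to zero. So $H(W)$ is a non-trivial segment of an unstable line of $A$. Likewise $H(W^s(q))$ is a full stable line of $A$. This line is dense and therefore meets $H(W)$. Thus $W$ meets $W^s(q)$.

Let $v\ne0$ be tangent to $W$. The sequence $Q(DF^{-n}v)$ is strictly decreasing, and it tends to zero along the times when $F^{-n}(x)$ returns close to $x$. Hence $Q(v)>0$. In the same way $Q(v)<0$ for non-zero vectors tangent to $W^s(q)$. So the intersection is transverse. The statement on stable curves is proved by reversing time.
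\end{proof}

The last lemma is a Liv\v sic type statement for the two fixed points.

\begin{lem}\label{livsic}
Assume that $F$ is ergodic. Let $\tau$ be smooth, let $\alpha\in\R$, and let $g$ be a measurable function with $|g|=1$ and $g\circ F=e^{i\alpha\tau}g$ almost everywhere. Then $e^{i\alpha\tau(q)}=1$ for $q=q_1(F)$ and $q=q_2(F)$.
\end{lem}

\begin{proof}
Choose a compact set of normalized measure greater than $1/2$ on which $g$ is continuous. Let $Z$ be the set of points along whose orbit the equation for $g$ holds, and whose forward and backward orbits visit this compact set with frequency greater than $1/2$. It is invariant and has full measure. Any two points $y,y'\in Z$ visit the compact set simultaneously infinitely often, in both directions of time. Hence
\begin{align}
\frac{g(y')}{g(y)}&=\exp\Bigl(i\alpha\sum_{k\ge0}\bigl[\tau(F^ky)-\tau(F^ky')\bigr]\Bigr)&&\text{if }y'\in W^s(y),\label{gs}\\
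\frac{g(y')}{g(y)}&=\exp\Bigl(i\alpha\sum_{k\ge1}\bigl[\tau(F^{-k}y')-\tau(F^{-k}y)\bigr]\Bigr)&&\text{if }y'\in W^u(y).\label{gu}
\end{align}

By Lemma \ref{homocl} and absolute continuity there is a local unstable curve $W$, almost every point of which lies in $Z$, which crosses $W^s(q)$ transversally at some point $x$. By the same lemma there are a compact arc $J\subset W^u(q)$ with $q$ in its interior, and a compact subset of a Pesin set, of positive measure, whose local stable curves cross the interior of $J$ transversally.

By the inclination lemma there are arcs $W_n\subset F^n(W)$ through $F^n(x)$ which converge to $J$ in $C^1$. The length of $F^{-k}(W_n)$ is exponentially small in $k$, uniformly in $n$. For $k\le n$ this follows from the hyperbolicity of $q$, and for $k>n$ from the backward contraction of $W$. Almost every point of each $W_n$ lies in $Z$. By absolute continuity, one of the above stable curves meets $W_n$, for all large $n$, at points $y_n\in Z$ which converge to a point of $J$. Then \eqref{gs} shows that $g(y_{n+1})/g(y_n)\to1$.

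Now fix $x_*\in W\cap Z$ and apply \eqref{gu} to $F^n(x_*)$ and $y_n$. Together with the equation for $g$ along the orbit of $x_*$, this gives
$$
g(y_n)=C\exp\Bigl(i\alpha\Bigl[\,\sum_{k=0}^{n-1}\tau(F^kx)+U_n\Bigr]\Bigr),
$$
where $C$ does not depend on $n$ and
$$
U_n=\sum_{k\ge1}\bigl[\tau(F^{-k}y_n)-\tau(F^{n-k}x)\bigr].
$$
Each term of this series converges as $n\to\infty$, and the terms are exponentially small in $k$ uniformly in $n$. So $U_n$ converges. Since $F^n(x)\to q$, we conclude that $g(y_{n+1})/g(y_n)\to e^{i\alpha\tau(q)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{near}]
Statement 1 follows from Lemma \ref{homocl} and (P1). The special flow is then ergodic. A non-constant eigenfunction would have a frequency $\alpha\ne0$ and would give a function $g$ as in Lemma \ref{livsic}. Both $\tau(q_1(F))$ and $\tau(q_2(F))$ would then lie in $2\pi\alpha^{-1}\Z$, contrary to the assumption. Statement 2 now follows from (P2).
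\end{proof}

\section{The model map as a limit of potential flows}\label{sec:stir}

We show that potential flows of tubes approximate area preserving isotopies, with parameters.

\begin{prop}\label{stir}
Let $G^c_t$, $c\in\mathcal B$, $0\le t\le2\pi$, be a smooth family of area preserving diffeomorphisms of $D$. Assume that $G_0^c=\mathrm{Id}$, that $G^c_t=G^c_\pi$ for $t\ge\pi$, and that $G_\pi^c(\Omega)=\Omega$. For every $r\ge2$ and $\eta>0$ there are a family of tubes $U^c$ with real analytic boundaries and a family of diffeomorphisms $\Psi^c:\Omega\to\Omega_0^c$ such that
$$
\|L^c_t\circ\Psi^c-G^c_t\|_{C^r(\Omega)}<\eta\qquad\text{for all }c\in\mathcal B,\ 0\le t\le2\pi.
$$
\end{prop}

\begin{proof}
{\bf Step 1}: \emph{harmonic Hamiltonians.} The isotopy $G^c_t$ is generated by a Hamiltonian $K^c_t$, which we extend smoothly to the disc $2D$. We approximate it in $C^\infty(2D)$, uniformly in $(t,c)$, by a polynomial in $x$ with coefficients smooth in $(t,c)$. This changes the flow near $D$ arbitrarily little.

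Write $\zeta=x_1+ix_2$. For holomorphic polynomials $P_1,P_2$ the Poisson bracket of the real parts is
$$
\{\operatorname{Re}P_1,\operatorname{Re}P_2\}=\operatorname{Im}\bigl(P_1'\,\overline{P_2'}\bigr).
$$
The functions $\operatorname{Im}(a\zeta^k\bar\zeta^l)$, $a\in\{1,i\}$, span the real polynomials. Hence our polynomial Hamiltonian is a finite sum $\sum_lb_l(t,c)\{h_l,k_l\}$, where $h_l$ and $k_l$ are harmonic polynomials.

Divide $[0,\pi]$ into intervals of length $\mu^2$. On the interval starting at $t$, replace the flow by the product over $l$ of the commutators of the time-$\mu$ maps of the Hamiltonians $h_l$ and $b_l(t,c)k_l$. Each commutator is ordered so that its leading term is $\mu^2$ times the Hamiltonian field of $b_l(t,c)\{h_l,k_l\}$. By Taylor's formula, on a neighborhood of $D$ and with any fixed number of derivatives, this product differs from the true step by $O(\mu^3)$. All intermediate maps within the step are $O(\mu)$-close to the identity. There are $\pi/\mu^2$ steps, each $O(\mu^2)$-close to the identity, so by Gronwall's inequality the total error is $O(\mu)$.

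We run the factors one after another, with time parametrizations that are constant near their ends. We obtain a smooth family of isotopies $\tilde G^c_t$, $0\le t\le\pi$, stationary near $t=0$ and $t=\pi$ and generated by harmonic Hamiltonians. It is as close to $G^c_t$ in $C^{r+3}(D)$ as we wish, uniformly in $(t,c)$.

Put $\Omega_t^c=\tilde G^c_t(\Omega)$ for $0\le t\le\pi$. The Hamiltonian field of a harmonic polynomial is the gradient of a harmonic polynomial. Its normal component on $\partial\Omega^c_t$ is the normal velocity of this boundary. By uniqueness in \eqref{neumann}, the potential flow of these sections is exactly $\tilde G^c_t$.

\smallskip
{\bf Step 2}: \emph{closing the tube.} The map $E^c=\tilde G^c_\pi\circ(G^c_\pi)^{-1}$ is close to the identity in $C^{r+3}(\Omega)$ and takes $\Omega$ to $\Omega^c_\pi$. Fix a smooth function $\chi:[\pi,2\pi]\to[0,1]$ equal to $0$ near $\pi$ and to $1$ near $2\pi$. For $\pi\le t\le2\pi$ let $\Omega_t^c$ be the image of $\Omega$ under
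$$
(1-\chi(t))E^c+\chi(t)\,\mathrm{Id},
$$
dilated so that it has the area of $\Omega$. Then $\Omega^c_{2\pi}=\Omega$, and we have a family of tubes.

For $t\ge\pi$ the sections are $C^{r+3}$-close to the fixed domain $\Omega$, and $V$ is small in $C^{r+2}$. By the Schauder estimates, $\nabla_x\varphi_0$ is small in $C^{r+1}$. Therefore $L^c_t$ stays $C^r$-close to $G^c_\pi=G^c_t$ on $[\pi,2\pi]$.

\smallskip
{\bf Step 3}: \emph{analytic boundaries.} Write the tubes just constructed as $\{\vartheta(c,t,x)\le0\}$ inside $\{|x|\le3\}$, where $\vartheta$ is smooth and $\nabla_x\vartheta\ne0$ on its zero set. Approximate $\vartheta$ in $C^\infty$ by a real analytic function. Then dilate each section to restore its area; the dilation factor is analytic and close to $1$. The new tubes have analytic boundaries and are as close to the old ones as we wish. Choose a family $\Psi^c:\Omega\to\Omega^c_0$ close to the identity. The required estimate follows from the continuity of the potential flow with respect to the tube.
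\end{proof}

\section{Proof of Theorems \ref{main} and \ref{stable}}\label{sec:proof}

We treat Cases I and II together. In Case II we first extend $F_0$ to an area preserving diffeomorphism of $D$.

Choose a smooth path $G_t$, $0\le t\le2\pi$, of area preserving diffeomorphisms of $D$ with $G_t=\mathrm{Id}$ near $t=0$ and $G_t=F_0$ for $t\ge3$. Put
$$
d(t)=\kappa(t)\cdot\frac{d}{dt}\bigl(G_t(q_1)-G_t(q_2)\bigr).
$$
The zeros of $\kappa$ are isolated. By letting the path begin with a suitably timed full rotation of $D$, we can therefore assume that $d\not\equiv0$.

We embed this path in a family with $N+1$ parameters. For each $p\in\mathcal P$ take a polynomial in $x-p$ of degree at most two without constant term, and multiply it by a fixed cutoff function equal to $1$ near $p$. The cutoffs have small disjoint supports. Let $a\in\R^N$ be the list of all coefficients, and let $P^a_t$ be the Hamiltonian flow of the sum. Let $\chi_1$ be a smooth function with $\chi_1(0)=0$ and $\chi_1(t)=1$ for $t\ge\pi$. For small $c=(a,b)\in\R^N\times\R$ set
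$$
G^c_t=P^a_{\chi_1(t)}\circ G_{t+b\,d(t)},\qquad F^c=G^c_{2\pi}|\Omega=P^a_1\circ F_0.
$$
Define
$$
\mathcal J(c)=\Bigl(j(F^c),\ \int_0^{2\pi}\kappa(t)\cdot\bigl[G_t^c(q_1(F^c))-G^c_t(q_2(F^c))\bigr]dt\Bigr)\in\R^{N+1}.
$$
At $c=0$, the derivative of the first component with respect to $a$ assigns to a Hamiltonian the value and the derivative of its vector field at each neutral point. This is an isomorphism onto $\R^N$. The first component does not depend on $b$. The derivative of the second component with respect to $b$ is $\int d^2\,dt>0$. Hence $D\mathcal J(0)$ is invertible.

Fix a closed ball $\mathcal B$ about $0$ on which $\mathcal J$ is an embedding and $F^c\in\mathcal N$. We have $\mathcal J(0)=(0,y_0)$ for some $y_0$. By Brouwer's theorem there is $\eta_0>0$ with the following property:
\begin{itemize}
\item[($*$)] every continuous map $\mathcal B\to\R^{N+1}$ at uniform distance less than $\eta_0$ from $\mathcal J$ takes all values $(0,y)$ with $|y-y_0|<\eta_0$.
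\end{itemize}

Apply Proposition \ref{stir} to the family $G^c_t$. If $\eta$ is small enough, then the following hold for all $c\in\mathcal B$:
\begin{itemize}
\item the map $F^c_\infty=(\Psi^c)^{-1}\circ L^c_{2\pi}\circ\Psi^c$ lies in $\mathcal N$;
\item replacing $F^c$ by $F^c_\infty$ and $G_t^c$ by $L^c_t\circ\Psi^c$ changes $\mathcal J(c)$ by less than $\eta_0/3$;
\item in Case I, each $\partial\Omega_t^c$ is a radial graph over the unit circle of $C^r$ norm less than $\delta/2$.
\end{itemize}
The tubes $U^c$ are now fixed. On $\partial\mathcal T_R$ a unit derivative along the core curve equals $(R\varrho)^{-1}\partial_t$. So in Case I the domains $U^c_R$ are $(r,\delta)$-close to $\mathcal T_R$ for all large $R$. In both cases their boundaries are real analytic.

For large $R$ and small $|\lambda|$, let $u^{c,\lambda}$ be the solution in $U^c_R$ obtained from $h_R$ by Lemma \ref{smalllambda}. It is transverse to the sections. Let $F$ and $\tau$ be its return map and return time, transferred to $\Omega$ by $\Psi^c$. They depend continuously on $c$. Set
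$$
\mathcal J_{R,\lambda}(c)=\Bigl(j(F),\ \pi R\Bigl(\frac{\tau(q_1(F))}{\tau(q_2(F))}-1\Bigr)\Bigr).
$$
First let $\lambda=0$. By Proposition \ref{slender}, and in particular by \eqref{time}, for all sufficiently large $R$ and all $c\in\mathcal B$ we have $F\in\mathcal N$ and $|\mathcal J_{R,0}(c)-\mathcal J(c)|<2\eta_0/3$. Fix such an $R$. By Lemma \ref{smalllambda} there is $\lambda_0>0$ such that for $|\lambda|<\lambda_0$ and all $c\in\mathcal B$ we have $F\in\mathcal N$ and $|\mathcal J_{R,\lambda}(c)-\mathcal J(c)|<\eta_0$.

Choose $y$ with $|y-y_0|<\eta_0$ such that $1+y/(\pi R)$ is irrational. By ($*$) there is $c\in\mathcal B$ with $\mathcal J_{R,\lambda}(c)=(0,y)$. Put $M=U^c_R$ and $u=u^{c,\lambda}$. Then $j(F)=0$, and $\tau(q_1(F))/\tau(q_2(F))$ is irrational. The map $F$ preserves the smooth area form $\nu$ given by the flux of $u$ through the section. The flow of $u$ with the volume is isomorphic to the special flow over $(F,\nu)$ with roof $\tau$. By Proposition \ref{near}, the field $u$ is hyperbolic and Bernoulli.

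In Case I the domain $M$ is a solid torus, and Theorem \ref{main} is proved.

In Case II we take $\lambda=0$. Since $F$ preserves each of the four boundary circles of $\Omega$, the boundary of $M$ consists of four tori. This proves Statement 1 of Theorem \ref{stable}. Now let $M'$ be $C^\infty$-close to $M$. Its boundary is still transverse to the planes $t=\mathrm{const}$. The Neumann problem defining \eqref{hR}, solved in $M'$, gives an irrotational solution which is $C^\infty$-close to $u$. Lemma \ref{smalllambda} then gives solutions in $M'$, for all small $|\lambda|$, which are $C^2$-close to $u$. After the section is identified with $\Omega$, their return maps lie in $\mathcal N$ and preserve smooth area forms. In Case II there are no neutral points, so the condition $j(F)=0$ is void. By Statement 1 of Proposition \ref{near}, all these solutions are hyperbolic and ergodic. This completes the proof of Theorem \ref{stable}. \qed

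\end{document}
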